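\documentclass[12pt]{amsart}

\usepackage{mathrsfs,amssymb,amsthm,amsfonts,amsmath}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\AAA}{\mathscr{A}}
\newcommand{\EEE}{\mathscr{E}}
\newcommand{\III}{\mathscr{I}}
\newcommand{\JJJ}{\mathscr{J}}
\newcommand{\MMM}{\mathscr{M}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\RRR}{\mathscr{R}}
\newcommand{\mumu}{{\boldsymbol{\mu}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
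\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rkPic}{\operatorname{rk}\Pic}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\len}{\operatorname{len}}

\def \ge {\geqslant}
\def \le {\leqslant}


\title{Birational automorphisms of cubic threefolds without points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth cubic threefold over a field of characteristic zero
with no points of degree coprime to $3$ and no lines over cubic
extensions. We find all Mori fiber spaces birational to $X$: they are $X$ itself
and the fibrations given by pencils of hyperplane sections.
We deduce that the birational automorphisms of $X$ are biregular and form
an abelian $3$-group of order at most~$81$.
This group is trivial for the generic cubic threefold, and
for a positive proportion of cubic threefolds over~$\QQ$.
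\end{abstract}

\maketitle

\section{Introduction}

A variety without points over its base field may have far fewer birational
automorphisms than it acquires over the algebraic closure.
For cubic surfaces this phenomenon is well understood.

\begin{theorem}[{\cite{Manin}, \cite[Theorems~1.4(i) and~2.10]{Shramov}}]
\label{theorem:surface}
Let $S$ be a smooth cubic surface over a field $\KK$ of characteristic zero,
and assume that $S(\KK)=\varnothing$.
\begin{itemize}
\item[(i)] If $\rkPic(S)=1$, then every birational map from $S$ to a Mori fiber
space is an isomorphism. In particular, $\Bir(S)=\Aut(S)$.
\item[(ii)] Any two automorphisms of $S$ commute.
\end{itemize}
\end{theorem}

The first assertion goes back to B.\,Segre and Yu.\,Manin, and the second is due to
C.\,Shramov. Other del Pezzo surfaces without points are treated in~\cite{STV}.

In dimension $3$ much less is known. A smooth complex cubic threefold is
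not rational~\cite{CG}, but it admits a great variety of Sarkisov links, and its group
of birational automorphisms is huge, see \cite{BL} and~\cite{Zikas}.
As far as we know, neither this group nor the set of Mori fiber structures has
been determined for any smooth cubic threefold over any field. One obstacle is that
such a threefold is never birationally rigid, since every pencil of hyperplane sections
turns it into a fibration in cubic surfaces. A finite group action can destroy
these pencils, and the cubic threefolds that are equivariantly birationally rigid
were recently described in~\cite{CKM}. A Galois action cannot destroy them.

Our main result says that under two arithmetic assumptions
these pencils are the only source of non-rigidity. The assumptions on a smooth cubic
threefold $X\subset\PP^4$ over $\KK$ are the following.
\begin{itemize}
\item[(A)] The degree of every closed point of $X$ is divisible by $3$.
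\item[(B)] No line on $X$ is defined over a cubic extension of $\KK$.
\end{itemize}
The Cassels--Swinnerton-Dyer conjecture predicts that (A) is equivalent to
$X(\KK)=\varnothing$. This is known over $p$-adic fields~\cite{Coray}, and its
analog for cubic surfaces is known over all fields~\cite{AS}.
Condition~(B) plays the role of the condition $\rkPic(S)=1$.

\begin{theorem}\label{theorem:main}
Let $X$ be a smooth cubic threefold over a field $\KK$ of characteristic zero
that satisfies {\rm(A)} and {\rm(B)}. Let $g\colon Y\to T$ be a Mori fiber space
over $\KK$, and let $\varphi\colon X\dasharrow Y$ be a birational map.
Then one of the following cases occurs.
\begin{itemize}
\item[(i)] The base $T$ is a point, and $\varphi$ is an isomorphism.
\item[(ii)] One has $T\cong\PP^1$, the map $g\circ\varphi$ is the projection from a plane
in $\PP^4$, and $\varphi$ induces an isomorphism between the generic fibers.
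\end{itemize}
\end{theorem}

For instance, $X$ is not birational to a conic bundle, although it becomes
birational to one over~$\bar{\KK}$. Theorem~\ref{theorem:main} leads to a
three-dimensional counterpart of the whole of Theorem~\ref{theorem:surface}.

\begin{theorem}\label{theorem:groups}
Let $X$ be a smooth cubic threefold over a field $\KK$ of characteristic zero
that satisfies {\rm(A)}.
\begin{itemize}
\item[(i)] The group $\Aut(X)$ is an abelian $3$-group of order at most $81$.
\item[(ii)] If $X$ also satisfies {\rm(B)}, then $\Bir(X)=\Aut(X)$.
\item[(iii)] For a suitable field $\KK$ and a suitable $X$ satisfying {\rm(A)} and {\rm(B)},
one has $\Bir(X)\cong\mumu_3^4$.
\end{itemize}
\end{theorem}

By the generic cubic threefold we mean the one whose $35$ coefficients are independent
variables over an algebraically closed field of characteristic zero; it is
considered over the field generated by these variables.

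\begin{corollary}\label{corollary:trivial}
The group $\Bir(X)$ is trivial for the generic cubic threefold. It is also trivial
for a positive proportion of cubic threefolds over $\QQ$, if integral
cubic forms are ordered by the maximal absolute value of their coefficients.
\end{corollary}

Theorem~\ref{theorem:main} fails without~(B), see Example~\ref{example:three-lines}.
We do not describe $\Bir(X)$ for the cubics that violate this condition.

Over $\mathbb{C}$, all Mori fiber structures were found for some other Fano varieties of
index~$2$, such as the double Veronese cone~\cite{Grinenko} and general hypersurfaces of
large dimension~\cite{Pukhlikov16}. Like these works, we use the method of maximal
singularities. The difficult step is to control linear systems on the fibration
in cubic surfaces. We start from Pukhlikov's notion of a supermaximal
singularity~\cite{Pukhlikov98}, but we cannot exclude it as he does:
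our fibration violates the $K^2$-condition, and its fibers need not be nodal.
Instead, we show that each fiber containing a non-canonical center lowers
the Euler characteristic of a certain vector bundle on $\PP^1$ by at least~$3$,
while a vanishing theorem bounds the total drop by~$9$. By~(A) such fibers come in triples,
and the borderline case can be worked out explicitly.
The description of models of cubic surfaces by lattices comes
from \cite{Corti96} and~\cite{Kollar}. For the use of Nadel vanishing in
birational rigidity see~\cite{CS}, and for the relation between
Euler characteristics and degrees of points see~\cite{ELW}.

\smallskip
The paper is organized in the following way.
Section~\ref{section:preliminaries} contains auxiliary facts.
In Section~\ref{section:centers} we study non-canonical centers on $X$.
Section~\ref{section:DVR} is devoted to a local statement about degenerations of cubic
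surfaces, which is applied to pencils of hyperplane sections
in Section~\ref{section:pencils}. Theorem~\ref{theorem:main} is proved in
Section~\ref{section:models}. Section~\ref{section:Aut} deals with biregular
automorphisms. In Section~\ref{section:examples} we give examples and finish the
proofs of Theorem~\ref{theorem:groups} and Corollary~\ref{corollary:trivial}.

\smallskip
\textbf{Notation and conventions.}
Throughout, $\KK$ is a field of characteristic zero with algebraic closure $\bar{\KK}$,
and $X\subset\PP^4$ is a smooth cubic threefold over $\KK$ with hyperplane class $H$.
Thus $-K_X\sim 2H$. We write $\mumu_n$ for the cyclic group of order~$n$.
Mori fiber spaces are projective and terminal; their $\QQ$-factoriality and Picard ranks
are understood over~$\KK$.

A curve is a reduced projective scheme of pure dimension $1$. Components, singular points,
degrees, multiplicities and lengths (denoted by $\len$) refer to $\bar{\KK}$. A point of a curve
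is \emph{planar} if its embedding dimension is at most $2$. It is a \emph{tripod} if the curve is
formally isomorphic there to the union of the coordinate axes in $\mathbb{A}^3$.
For a mobile linear system $\MMM$, we denote by $M_1$ and $M_2$ two general members.
Singularities of the pairs involving $c\MMM$ and the multiplier ideals $\JJJ(c\MMM)$
are defined via the base ideal of $\MMM$. We freely use the vanishing theorems of
Kawamata--Viehweg and Nadel, Castelnuovo--Mumford regularity~\cite{Lazarsfeld},
and inversion of adjunction~\cite{Kawakita}.

\section{Preliminaries}
\label{section:preliminaries}

Condition (A) is preserved by finite extensions of degree coprime to~$3$. It is also preserved by
the extension $\KK(t)/\KK$, because specialization of zero-cycles preserves the degree.

\begin{lemma}\label{lemma:mod-3}
Suppose that $X$ satisfies {\rm(A)}. Then $\chi(\mathscr{F})$ is divisible by $3$ for every
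coherent sheaf $\mathscr{F}$ on $X$ with support of dimension at most $1$.
In particular, the degree of every one-cycle on $X$ defined over $\KK$ is divisible by~$3$.
\end{lemma}

\begin{proof}
The Grothendieck group of such sheaves is generated by the structure sheaves of closed points
and of normalizations $\tilde{B}$ of integral curves. For the former the assertion is~(A).
For the latter, $-2\chi(\OOO_{\tilde{B}})$ is the degree of a canonical divisor, and the image of this divisor is a
zero-cycle on $X$. Finally, $\deg B=\chi(\OOO_B(1))-\chi(\OOO_B)$.
\end{proof}

\begin{corollary}\label{corollary:degree-3}
Suppose that $X$ satisfies {\rm(A)} and {\rm(B)}. Then every effective one-cycle of degree $3$
on $X$ defined over $\KK$ is a smooth plane cubic. In particular, every plane
defined over $\KK$ intersects $X$ in a smooth curve.
\end{corollary}

\begin{proof}
By Lemma~\ref{lemma:mod-3}, such a cycle is a curve $C$ irreducible over $\KK$. By (B) it is
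geometrically irreducible. It is not a twisted cubic since $\chi(\OOO_C)\neq 1$.
Thus $C$ is a plane cubic, and its singular point would be a $\KK$-point.
\end{proof}

We need two standard local inequalities.

\begin{theorem}[{\cite[Theorem~3.1 and Corollary~3.4]{Corti00}}]
\label{theorem:Corti}
Let $\MMM$ be a mobile linear system on a smooth variety $W$, let $P\in W(\bar{\KK})$, and let $c>0$.
\begin{itemize}
\item[(i)] Suppose that $\dim W=2$. If $\JJJ(c\MMM)\subset\mathfrak{m}_P$, then $c^2(M_1\cdot M_2)_P\ge 4$.
If this inclusion is strict at $P$, then $c^2(M_1\cdot M_2)_P\ge 8$.
\item[(ii)] Suppose that $\dim W=3$. If $P$ is the center of a divisor with negative discrepancy
with respect to $(W,c\MMM)$, then $c^2\mult_P(M_1\cdot M_2)>4$.
\end{itemize}
\end{theorem}

To obtain the second part of (i), note that in this case $\JJJ(c\MMM)$ misses the equation of some smooth
curve germ $\Delta$ through $P$. So the pair $(W,c\MMM-\Delta)$ is not Kawamata log terminal, and
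\cite[Theorem~3.1]{Corti00} applies with $a_1=2$ and $a_2=1$.

In the next two lemmas we work over $\bar{\KK}$.

\begin{lemma}\label{lemma:residual}
The following assertions hold.
\begin{itemize}
\item[(i)] If a Gorenstein curve $W$ is a union of curves $W_1$ and $W_2$ without common
components, then
$$
\len(W_1\cap W_2)=\deg\left(\omega_W\vert_{W_1}\right)+2\chi(\OOO_{W_1}).
$$
\item[(ii)] Let $\Gamma$ be a curve with planar singularities on a smooth projective threefold. Let $M$ be
an effective divisor with multiplicity at least $\mu\ge 1$ along every component of $\Gamma$, and let $R$ be a
curve with no components in $M$. Then
$$
M\cdot R\ge\mu\len(\Gamma\cap R).
$$
\end{itemize}
\end{lemma}

\begin{proof}
The ideal of $W_2$ in $W$ is isomorphic to $\omega_{W_1}\otimes\omega_W^{-1}$. Hence
$$
\chi(\OOO_{W_1})-\len(W_1\cap W_2)=\chi(\OOO_W)-\chi(\OOO_{W_2})=
-\chi(\OOO_{W_1})-\deg\left(\omega_W\vert_{W_1}\right),
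$$
which gives (i). In (ii) the curve $\Gamma$ is a local complete intersection, so
$\III_\Gamma^\mu$ has no embedded primes and contains the local equations of $M$.
If $h$ is a general element of the stalk of $\III_\Gamma$ at $P\in\Gamma\cap R$, then comparing the orders
on the branches of $R$ we get $(M\cdot R)_P\ge\mu\len(\OOO_{R,P}/h)\ge\mu\len(\OOO_{\Gamma\cap R,P})$.
\end{proof}

\begin{lemma}\label{lemma:test}
Let $\Gamma\subset X$ be a curve of degree $e$ with $\tau$ tripods and with all other points planar.
Suppose that $\III_\Gamma(k)$ is globally generated, and let $D$ be a general member of $|\III_\Gamma(k)|$.
Let $\MMM\subset|mH|$ be a mobile linear system of multiplicity exactly $\mu$ along every component
of $\Gamma$, and of multiplicity at least $\mu$ at $N$ points of $D\setminus\Gamma$. Then
$$
3km^2-2em\mu+\left(\frac{\tau}{2}-2\chi(\OOO_\Gamma)-(k-2)e\right)\mu^2\ge N\mu^2.
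$$
\end{lemma}

\begin{proof}
Being singular at a given smooth point of $\Gamma$ imposes two conditions on $D$, and being singular at
a planar singular point imposes one. The ideal of a tripod is $(xy,yz,zx)$.
Thus $D$ has ordinary double points at the tripods and is smooth elsewhere.
On its minimal resolution, the proper transform $\tilde{\Gamma}$ of $\Gamma$ meets each exceptional curve $E_i$
at three points, and $\chi(\OOO_{\tilde{\Gamma}})=\chi(\OOO_\Gamma)+2\tau$.
Since $K_D\sim(k-2)H\vert_D$, the adjunction formula gives
$$
\Gamma^2=\left(\tilde{\Gamma}+\frac{3}{2}\sum E_i\right)^2=\tilde{\Gamma}^2+\frac{9\tau}{2}
=\frac{\tau}{2}-2\chi(\OOO_\Gamma)-(k-2)e.
$$
The surface $D$ has a general normal direction along each component of $\Gamma$, and contains no other
base curves of $\MMM$. Hence $\MMM\vert_D=\mu\Gamma+\RRR$ with $\RRR$ mobile.
The required inequality is $\RRR^2\ge N\mu^2$.
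\end{proof}

\section{Non-canonical centers}
\label{section:centers}

In this section we assume that $X$ satisfies (A) and (B), and prove the following.

\begin{proposition}\label{proposition:centers}
Let $\MMM\subset|mH|$ be a mobile linear system defined over $\KK$.
If the pair $\left(X,\frac{2}{m}\MMM\right)$ is not canonical, then there is a smooth plane cubic $C\subset X$
defined over $\KK$ such that $\mult_C\MMM>m/2$.
\end{proposition}

Let $B\subset X$ be a curve irreducible over $\KK$ with
$$
\mu=\mult_B\MMM>\frac{m}{2}.
$$
Set $d=\deg B$ and $\chi=\chi(\OOO_B)$. Both numbers are divisible by $3$. Since
$d\mu^2\le 3m^2$, we have $d\le 9$. If $d=3$, then $B$ is a smooth plane cubic by
Corollary~\ref{corollary:degree-3}. In Lemmas~\ref{lemma:hyperplane}--\ref{lemma:quadrics}
we suppose that $d\in\{6,9\}$, and in Lemma~\ref{lemma:curves} we derive a contradiction.

\begin{lemma}\label{lemma:hyperplane}
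The components of $B$ contained in a hyperplane $\Lambda\subset\PP^4_{\bar{\KK}}$ have total degree at most $5$.
\end{lemma}

\begin{proof}
They appear with multiplicity greater than $m/2$ in the effective cycle $M_1\cdot\Lambda$ of degree $3m$.
\end{proof}

\begin{lemma}\label{lemma:Nadel}
There is a curve $\hat{B}\supset B$ on $X$, defined over $\KK$ and of degree at most $9$, such that
$H^i(X,\III_{\hat{B}}(k))=0$ for all $i>0$ and $k\ge 2$. In particular, if $d=9$, then
$$
h^0(\III_B(2))=-3-\chi.
$$
\end{lemma}

\begin{proof}
Put $\JJJ=\JJJ\left(\frac{2}{\mu}\MMM\right)$. Since $2m/\mu<4$, Nadel vanishing gives
$H^i(\JJJ(k))=0$ for $i>0$ and $k\ge 2$. Let $\hat{B}$ be the union of the curves in the support of $\OOO_X/\JJJ$;
it contains $B$. Let $B'$ be the union of those components of $\hat{B}$ at whose generic points $\JJJ$ is not radical.
Applying Theorem~\ref{theorem:Corti}(i) on a general hyperplane section, we get
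$$
\mu^2\left(\deg\hat{B}+\deg B'\right)\le 3m^2<12\mu^2.
$$
Both curves are defined over $\KK$, so $\deg\hat{B}\le 9$. If $B'$ is not empty, then either $B'\supset B$, or
$\deg\hat{B}\ge 9$ and $\deg B'\ge 3$. Both options contradict the above inequality.
Thus $\III_{\hat{B}}/\JJJ$ has finite length, and the vanishing follows.
If $d=9$, then $\hat{B}=B$ and $h^0(\III_B(2))=15-(18+\chi)$.
\end{proof}

\begin{lemma}\label{lemma:planar}
All singular points of $B$ are planar. If $d=6$, then $B$ is either geometrically irreducible, or a disjoint union
of two plane cubics, or a union of six lines no three of which have a common point.
\end{lemma}

\begin{proof}
A non-planar point has multiplicity at least $3$, and has at least three Galois conjugates by~(A).
If $B$ were geometrically irreducible and had such a point, then a hyperplane through three of its conjugates and one more point of $B$
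would contain $B$, contrary to Lemma~\ref{lemma:hyperplane}. So we assume that $B$ is geometrically reducible.

Let $d=6$. If $B$ consists of two cubics, they are plane cubics by Lemma~\ref{lemma:mod-3}
applied over a quadratic extension. By Lemma~\ref{lemma:hyperplane} their planes meet in a single point. It is a $\KK$-point,
so the cubics are disjoint. The curve $B$ cannot consist of three conics, since their residual lines would
contradict~(B). Suppose that $B$ consists of six lines, and that there is a Galois orbit of $N$ points
each lying on $j\ge 3$ of them. Then every line contains $Nj/6$ of these points and meets
$(j-1)Nj/6$ other lines there. Since $3$ divides $N$ and $6$ divides $Nj$, the latter number is at least $6$, which is absurd.

Let $d=9$. Choose a finite Galois extension of $\KK$ over which all components and singular points of $B$ are defined,
and a Sylow $3$-subgroup $\Theta$ of its Galois group. Then $\Theta$ acts transitively on the components of $B$.
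By~(A) it fixes no point of $X$.

Suppose that $B$ consists of three irreducible plane cubics $C_i$. By Lemma~\ref{lemma:hyperplane} the planes of
$C_i$ and $C_j$ meet in a single point $O_{ij}$. A general hyperplane through $C_1$ meets $C_j$, $j=2,3$, at
$3-\mult_{O_{1j}}C_j$ points outside $C_1$. It cannot happen that $C_2$ is singular at $O_{12}$ and $C_3$ is singular at $O_{13}$.
Indeed, by symmetry $C_3$ would also be singular at $O_{23}$, so that $O_{13}=O_{23}$ would be the common point
of the three planes, which is fixed by $\Theta$. Hence Lemma~\ref{lemma:test} applies with $\Gamma=C_1$, $k=1$, and $N=3$.
It gives $3m^2-6m\mu\ge 0$, a contradiction.

We are left with three twisted cubics or nine lines. Suppose that $B$ has a non-planar point $P$. We claim that:
\begin{itemize}
\item[$(*)$] the $\Theta$-orbit of $P$ consists of three points $P_1,P_2,P_3$ spanning a plane $\Pi$, and
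$B=B_1\cup B_2\cup B_3$, where each $B_i$ is either a twisted cubic or a union of three concurrent non-coplanar lines,
and $B_i\cap\Pi=\{P_1,P_2,P_3\}$.
\end{itemize}
In the case of twisted cubics, $P$ lies on all three of them, and two of them share at most three points by
Lemma~\ref{lemma:hyperplane}. This gives~$(*)$.

In the case of lines, let $j\ge 3$ be the number of lines through $P$, and let $N$ be the length of the $\Theta$-orbit of $P$.
These $j$ lines lie in the tangent hyperplane $\Lambda$ to $X$ at $P$, so $j\le 5$. As above, $9$ divides $Nj$, and $(j-1)Nj/9\le 8$.
Hence $j=3$ and $N\in\{3,9\}$. If $N=9$, each of the three lines through $P$ meets at least four of the remaining six lines,
which gives $12$ incidences. However, at most two of the six lines lie in $\Lambda$. Each of those meets at most two of the three non-coplanar lines,
and each line outside $\Lambda$ meets at most one. This allows only $8$ incidences. Thus $N=3$, and every line contains exactly one point $P_i$
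of the orbit.

Choose a $\Theta$-invariant plane $\Pi$ containing the points $P_i$. It contains no line of $B$, since otherwise it would contain all of them.
Call two lines equivalent if they span the same hyperplane with $\Pi$.
We have $\chi\le-3$ by Lemma~\ref{lemma:Nadel}, so $B$ is not a disjoint union of three triples of concurrent lines. Therefore, some two lines passing
through different points $P_i$ meet outside $\Pi$, and thus are equivalent. By Lemma~\ref{lemma:hyperplane} and transitivity,
each equivalence class consists of three lines. Its stabilizer in $\Theta$ permutes them cyclically,
so they meet pairwise and pass through different points $P_i$. If they were coplanar, the points $P_i$ would be collinear, and
two classes would lie in one hyperplane. Hence they are concurrent and non-coplanar, which proves~$(*)$.

The curves $B_i$ span three distinct hyperplanes $\Lambda_i\supset\Pi$. Put $\Gamma=B_1\cup B_2$.
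This curve has nodes at the points $P_i$, at most two tripods, and no other singularities; also, $\chi(\OOO_\Gamma)=-1$.
A quadratic form on $\Pi$ vanishing at $P_1,P_2,P_3$ extends uniquely to a quadratic form on $\Lambda_i$ vanishing on $B_i$,
and these extensions generate the ideal of $B_i$. Gluing them for $i=1,2$ and adding the quadric $\Lambda_1\cup\Lambda_2$, we see
that $\III_\Gamma(2)$ is globally generated.

In formal coordinates on $X$ at $P_i$, the curve $\Gamma$ is given by $z=xy=0$, and $B_3$ is tangent to neither of its branches.
If $z$ vanished on $B_3$ to order at least $2$, then $B$ would lie on a smooth surface $z=uxy$ for a suitable function $u$. So $z$ vanishes on $B_3$ to
order~$1$. Hence a general member of $|\III_\Gamma(2)|$ meets $B_3$ at three points outside $\Gamma$.
Now Lemma~\ref{lemma:test} with $k=2$ and $N=3$ gives $6m^2-12m\mu\ge 0$, a contradiction.
\end{proof}

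\begin{lemma}\label{lemma:quadrics}
One has $h^0(\III_B(2))\ge 3$. If $d=6$, then $\chi=0$.
\end{lemma}

\begin{proof}
Let $d=9$. By Lemma~\ref{lemma:Nadel} it is enough to exclude the value $\chi=-3$.
The same lemma and the equality $h^3(\III_B(1))=h^3(\OOO_X(1))=0$ show that $\III_B$ is $4$-regular, so that $\III_B(4)$ is globally generated.
If $\chi=-3$, then Lemma~\ref{lemma:test} with $\Gamma=B$, $k=4$, and $\tau=N=0$ gives
$$
0\le 12m^2-18m\mu-12\mu^2=6(m-2\mu)(2m+\mu)<0.
$$

Let $d=6$. By Lemma~\ref{lemma:Nadel} we have $h^1(\OOO_{\hat{B}}(2))=0$ and $\chi(\OOO_{\hat{B}}(2))\le 15$.
Either $\hat{B}=B$, or $\hat{B}=B\cup C$ for a smooth plane cubic $C$. In the latter case
$\len(B\cap C)\le 6$, as one sees by intersecting $B$ with a general hyperplane through $C$.
In both cases $\chi(\OOO_{\hat{B}}(2))\ge 12+\chi$, so $\chi\le 3$.

Now we go through the cases of Lemma~\ref{lemma:planar}.
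An integral sextic spanning $\PP^4$ has arithmetic genus at most $2$ by Castelnuovo's bound, and hence $\chi=0$.
The same holds for two disjoint plane cubics. If $B$ consists of six lines each meeting $r$ others, then $\chi=6-3r$, so $r\ge 1$.
If $r=1$, then $B$ is a union of three conjugate reducible conics, and their residual lines contradict~(B).
If $r\ge 3$, take two skew lines of $B$. At least two other lines meet both of them, and so lie in the hyperplane they span.
Each of the last two lines meets at least two of these four, at distinct points, so it lies in this hyperplane as well. This
contradicts Lemma~\ref{lemma:hyperplane}. Thus $r=2$ and $\chi=0$.

Finally, $\OOO_B(2)$ is a quotient of $\OOO_{\hat{B}}(2)$, so $h^1(\OOO_B(2))=0$ and $h^0(\OOO_B(2))=12$.
\end{proof}

\begin{lemma}\label{lemma:curves}
The cases $d=6$ and $d=9$ do not occur.
\end{lemma}

\begin{proof}
The linear system $|\III_B(2)|$ has dimension at least $2$. If it had a fixed component or were composed of a pencil, its members
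would be sums of two hyperplane sections, and $B$ would lie in a hyperplane. So this is not the case, and
two of its general members defined over $\KK$ intersect in a one-dimensional scheme $W$ with the cycle
$$
B+R_0+R.
$$
Here $R\neq 0$ is the moving part, which is reduced and has no components in the base locus of $\MMM$,
and $R_0$ is an effective cycle supported in the base locus of $|\III_B(2)|$.
All degrees are divisible by $3$, and their sum is $12$. Thus either $R_0=0$, or $d=6$ and
both $R$ and $R_0$ are smooth plane cubics by Corollary~\ref{corollary:degree-3}. In particular, $W$ is reduced.
Note that $\omega_W\cong\OOO_W(2)$.

We claim that $\len(B\cap R)=2\deg R$. If $d=9$, then $R$ is a plane cubic, and we apply Lemma~\ref{lemma:residual}(i) with $W_1=R$.
If $d=6$ and $R_0=0$, we apply it with $W_1=B$ and use the equality $\chi=0$. If $R_0\neq 0$, we apply it with $W_1=R_0$ and with
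$W_1=B\cup R$. This gives $6=18+2\chi(\OOO_{B\cup R})$, so that $\len(B\cap R)=-\chi(\OOO_{B\cup R})=6$.

Now Lemma~\ref{lemma:residual}(ii) yields $m\deg R\ge 2\mu\deg R$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:centers}]
There is a divisor $E$ over $X_{\bar{\KK}}$ with discrepancy $a=a(E,X)$ such that $\ord_E\MMM>ma/2$.
If its center is a curve, then the multiplicity of $\MMM$ along this curve exceeds $m/2$, and we are done by
Lemma~\ref{lemma:curves} and Corollary~\ref{corollary:degree-3}.

Suppose that the center is a point $P$. Then $a\ge 2$, and so $\ord_E\MMM>m(a+1)/3$.
Therefore, for $c$ slightly less than $3/m$ the ideal $\JJJ=\JJJ(c\MMM)$ vanishes at $P$ and at its conjugates.
By Nadel vanishing and Lemma~\ref{lemma:mod-3},
$$
h^0(\JJJ(1))=5-\chi\big((\OOO_X/\JJJ)(1)\big)\equiv 2\pmod 3.
$$
Since this number is less than $5$, it equals $2$. Thus all conjugates of $P$ lie in a plane defined over $\KK$, which cuts out a smooth curve
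$C$ on $X$. Take three conjugates $P_1,P_2,P_3$, and write $M_1\cdot M_2=\alpha C+\Omega$, where the support of $\Omega$ does not contain $C$.
A general hyperplane through $C$ shows that $\deg\Omega\ge\sum\mult_{P_i}\Omega$. By Theorem~\ref{theorem:Corti}(ii),
$$
3m^2=3\alpha+\deg\Omega\ge\sum_{i=1}^3\mult_{P_i}(M_1\cdot M_2)>3m^2.
$$
So the center cannot be a point.
\end{proof}

\section{Degenerations of cubic surfaces}
\label{section:DVR}

In this section we work over $\bar{\KK}$. Let $O$ be the local ring of a point of $\PP^1$, with a uniformizer $t$.
Let $V\subset\PP^3_O$ be a cubic hypersurface which is a regular scheme, and whose special fiber $F$ is an integral surface.
The free $O$-module $A=H^0(V,-K_V)$ of rank $4$ can be identified with the module of linear forms.

Let $E$ be a divisor over $V$ whose center is a closed point $P\in F$. Put $\nu=\ord_E$, $a=a(E,V)$, and $b=\nu(t)$. Define
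$$
A_E=\left\{s\in A[1/t] \mid \nu(s)\ge a\right\},
$$
where $\nu(s)$ is computed in a local trivialization of $-K_V$ at $P$.
In other words, $A_E$ consists of the anticanonical sections on the generic fiber that remain regular
anticanonical sections at the generic point of $E$.

\begin{lemma}\label{lemma:lattice}
The module $A_E$ is free of rank $4$, and its relative index
$$
\delta(E)=\len\big(A/(A\cap A_E)\big)-\len\big(A_E/(A\cap A_E)\big)
$$
is at least $3$. If $\delta(E)=3$, then $b=1$, and the generic fiber of $V$ extends to a normal cubic hypersurface
$V'\subset\PP^3_O$ whose special fiber is integral and defines the valuation~$\nu$. In this case $H^0(V',-K_{V'})=A_E$.
\end{lemma}

\begin{proof}
Call a basis $x_0,\ldots,x_3$ of $A$ adapted if $x_1,x_2,x_3$ vanish at $P$.
We work in the chart $x_0=1$, and put $w_i=\nu(x_i)$. Thus $w_0=0$ and $w_1,w_2,w_3\ge 1$.
The maximal ideal $\mathfrak{m}$ of $\OOO_{V,P}$ is generated by $t,x_1,x_2,x_3$.
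Recall that $a+1$ is at least the sum of the values of $\nu$ on any regular system of parameters.

If $F$ is singular at $P$, then $t\in\mathfrak{m}^2$, and therefore
\begin{equation}\label{eq:singular}
a+1\ge w_1+w_2+w_3.
\end{equation}
If $F$ is smooth at $P$, we can renumber the basis so that $t,x_1,x_2$ generate $\mathfrak{m}$ and $w_1\le w_2$.
Let $h$ be a general linear combination of $x_1$ and $x_2$. The plane section $F\cap\{x_3=0\}$ has multiplicity at most $3$ at $P$,
so $x_3$ vanishes to order at most $3$ on the smooth curve germ $t=h=0$. Applying inversion of adjunction twice, we see that the pair
$$
\left(V,\ F+\{h=0\}+\tfrac{1}{3}\{x_3=0\}\right)
$$
is log canonical at $P$. Hence in this case
\begin{equation}\label{eq:smooth}
a+1\ge b+w_1+w_2,\qquad a+1\ge b+w_1+\frac{w_3}{3}.
\end{equation}

In particular, the sum $\sum w_i$ is bounded. Choose an adapted basis for which it is maximal. Then
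$$
\nu\left(\sum\lambda_ix_i\right)=\min_i\big(\nu(\lambda_i)+w_i\big)
$$
for all $\lambda_i\in O[1/t]$. Indeed, suppose that this fails. Discard the terms where the minimum is not attained, and choose among
the remaining ones the index $j$ with the largest $w_j$. Then $j\neq 0$, and replacing $x_j$ by $\sum(\lambda_i/\lambda_j)x_i$ gives an adapted basis with a larger
sum. It follows that $A_E$ has the basis $t^{\lceil(a-w_i)/b\rceil}x_i$, and
$$
\delta(E)=\sum_{i=0}^3\left\lceil\frac{a-w_i}{b}\right\rceil.
$$

If $F$ is singular at $P$, then all four terms are positive by~\eqref{eq:singular}, so $\delta(E)\ge 4$.
If $F$ is smooth at $P$, then~\eqref{eq:smooth} gives $w_1+w_2\le a+1-b$ and $w_3\le 3(a-b)$. Hence
$$
\delta(E)\ge\frac{4a-w_1-w_2-w_3}{b}\ge 4-\frac{1}{b}\ge 3.
$$

Suppose that $\delta(E)=3$. Then all these inequalities are equalities, so that
$$
b=w_1=1,\qquad w_2=k,\qquad w_3=3k,\qquad a=k+1
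$$
for some $k\ge 1$. Since $a+1=b+w_1+w_2$, the divisor $E$ is a log canonical place of the normal crossing divisor $tx_1x_2=0$.
Thus $\nu$ is the monomial valuation in $t,x_1,x_2$ with weights $1,1,k$. Put
$$
y_1=x_1/t,\qquad y_2=x_2/t^k,\qquad y_3=x_3/t^{3k}.
$$
These functions have value $0$, and the residues of $y_1$ and $y_2$ on $E$ are algebraically independent.

Write the equation of $V$ as $G(x_1,x_2)+x_3U(x_1,x_2,x_3)=0$, with coefficients in $O$.
Since $t,x_1,x_2$ generate $\mathfrak{m}$, we have $U(P)\neq 0$. Hence $\nu(G)=3k$, which means that
$G(ty_1,t^ky_2)=t^{3k}G'(y_1,y_2)$ for a polynomial $G'$ over $O$. As $F$ contains no plane, some monomial $x_1^ix_2^j$ appears in $G$
with a unit coefficient. The inequalities $3k\le i+kj\le k(i+j)\le 3k$ show that the reduction $\bar{G}'$ of $G'$ modulo $t$ has degree~$3$.
Therefore, in the coordinates $y_i$ we obtain a cubic hypersurface $V'$ over $O$ whose special fiber is the integral cubic surface
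$$
\bar{G}'(y_1,y_2)+U(P)y_3=0.
$$
The hypersurface $V'$ is regular in codimension $1$, and so it is normal. The center of $\nu$ on $V'$ is the generic point of the special fiber,
which proves the remaining assertions.
\end{proof}

\section{Pencils of hyperplane sections}
\label{section:pencils}

In this section we assume that $X$ satisfies~(A). Let $C\subset X$ be a smooth plane cubic defined over $\KK$, and let $V$ be the blow up of $X$
along $C$. The projection from the plane of $C$ gives a morphism $f\colon V\to\PP^1$; denote by $F$ the class of a fiber over a $\KK$-point.
The fibers are hyperplane sections of $X$, so they are normal cubic surfaces. The divisor $-K_V\sim H+F$ is ample, and
$$
\AAA=f_*\OOO_V(-K_V)\cong\OOO_{\PP^1}(2)\oplus\OOO_{\PP^1}(1)^{\oplus 3},\qquad \chi(\AAA)=9.
$$
The generic fiber $S$ of $f$ is a smooth cubic surface over $\KK(t)$ all of whose closed points have degree divisible by $3$.
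Its Picard rank is $1$, because $\Pic(V)$ is generated by $H$ and $F$.

We fix a mobile linear system $\MMM$ on $V$, defined over $\KK$, such that
$$
\MMM\sim-nK_V+lF,\qquad n>0,\quad l>0.
$$

\begin{lemma}\label{lemma:vertical-curves}
One has $\mult_\Gamma\MMM\le n$ for every irreducible curve $\Gamma$ in a geometric fiber of $f$.
\end{lemma}

\begin{proof}
The divisor $M_1$ cuts out a cycle of degree $3n$ on the fiber. So we may assume that $e=\deg\Gamma\le 2$.
Then $\Gamma$ is smooth and is cut out in $\PP^3$ by surfaces of degree $e$. A general such surface intersects the fiber
in a reduced curve $\Gamma\cup R$, where $R$ has degree $2e$ and has no components in the base locus of $\MMM$.
By Lemma~\ref{lemma:residual}(i), $\len(\Gamma\cap R)=e(e-1)+2=2e$. It remains to apply Lemma~\ref{lemma:residual}(ii).
\end{proof}

\begin{lemma}\label{lemma:good-fibers}
Let $p\in\PP^1$ be a closed point of degree coprime to $3$, and let $F_p=f^*p$.
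Then the pair $\left(V,F_p+\frac{1}{n}\MMM\right)$ is log canonical near $F_p$.
\end{lemma}

\begin{proof}
Condition (A) holds over the residue field of $p$. Hence $F_p$ is not a cone, and so it has Du Val singularities~\cite{BW}.
Put $D=M_1\vert_{F_p}$. By inversion of adjunction it is enough to check that $\left(F_p,\frac{1}{n}D\right)$ is log canonical.
Otherwise the ideal $\JJJ=\JJJ(cD)$ is non-trivial for some $c<1/n$. Then $h^0(\JJJ)=0$, and the higher cohomology of $\JJJ$
is zero by Nadel vanishing. So $\chi(\OOO_{F_p}/\JJJ)=1$ over the residue field of $p$, which contradicts Lemma~\ref{lemma:mod-3}.
\end{proof}

\begin{proposition}\label{proposition:pencil}
Let $\pi\colon Z\to V$ be a log resolution of $\MMM$, and let $M$ be the class of the free part of $\pi^*\MMM$.
Then $K_Z+\frac{1}{n}M$ is pseudo-effective.
\end{proposition}

\begin{proof}
The assertion does not depend on the resolution. We choose it over $\KK$ so that the exceptional divisors, together with the preimages of the finitely many fibers
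that contain the center of one of them, have simple normal crossings. For a prime divisor $E$ on $Z$, put $a_E=a(E,V)$ and $\nu_E=\ord_E\MMM$.
If $E$ lies over a closed point $p\in\PP^1$, let $b_E$ be its multiplicity in $\pi^*F_p$. We have
\begin{equation}\label{eq:adjoint}
K_Z+\frac{1}{n}M\sim_{\QQ}\frac{l}{n}\pi^*F+\sum_E\left(a_E-\frac{\nu_E}{n}\right)E.
\end{equation}

On $S$ one has $M_1\cdot M_2=3n^2$, and every geometric base point has at least three conjugates. So all local intersection numbers
are at most $n^2$, and all multiplicities are at most $n$. Together with Theorem~\ref{theorem:Corti}(i), this shows that
for every $E$ dominating $\PP^1$
\begin{equation}\label{eq:horizontal}
\nu_E\le na_E,\qquad\text{and}\qquad c\nu_E<a_E+1\ \text{ for all } c<2/n.
\end{equation}

For a closed point $p\in\PP^1$, set
$$
\gamma_p=\max_{E\text{ over }p}\ \frac{\nu_E/n-a_E}{b_E}.
$$
The proper transform of $F_p$ shows that $\gamma_p\ge 0$. Let $\Sigma$ be the finite set of points with $\gamma_p>0$.
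If $\sum\gamma_p\deg p\le l/n$, then the right hand side of~\eqref{eq:adjoint} is $\QQ$-linearly equivalent to an effective divisor, and we are done.
Suppose that
\begin{equation}\label{eq:supermaximal}
\sum_{p\in\Sigma}\gamma_p\deg p>\frac{l}{n}.
\end{equation}
For $p\in\Sigma$, choose a divisor $E_p$ where the maximum is attained. Its center on $V$ is a closed point by Lemma~\ref{lemma:vertical-curves}.
The degree of $p$ is divisible by $3$, since otherwise Lemma~\ref{lemma:good-fibers} would give $\nu_E/n-a_E\le 1-b_E\le 0$ for all $E$ over $p$.

Choose rational numbers $0<\varepsilon\ll\eta\ll 1$, put $c=2/n-\varepsilon$, and consider the $\QQ$-divisor
$$
N=\pi^*\Big(-2K_V+\sum_{p\in\Sigma}(2\gamma_p-\eta)F_p\Big)-c\sum_E\nu_EE.
$$
We have $N\sim_{\QQ}cM+\pi^*(-\varepsilon nK_V+\theta F)$, where
$$
\theta=\sum_{p\in\Sigma}(2\gamma_p-\eta)\deg p-cl
$$
is positive by~\eqref{eq:supermaximal}. So $N$ is nef and big. By Kawamata--Viehweg vanishing and the Leray spectral sequence, the vector bundle
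$$
\EEE=(f\circ\pi)_*\OOO_Z\big(K_Z+\lceil N\rceil\big)
$$
satisfies $H^1(\PP^1,\EEE)=0$.

Write $K_Z+\lceil N\rceil=\pi^*(-K_V)+\sum e_EE$. If $E$ dominates $\PP^1$, then $e_E\ge 0$ by~\eqref{eq:horizontal}, and $e_E=0$ unless $E$ is exceptional.
Thus the generic fiber of $\EEE$ is the whole space $H^0(S,-K_S)$. For the proper transforms of the fibers outside $\Sigma$ we have $e_E=0$.
Finally, for $E=E_p$ we have
$$
e_E=a_E+\left\lceil-2a_E-\eta b_E+\varepsilon\nu_E\right\rceil=-a_E.
$$

Now we pass to $\bar{\KK}$. For each geometric point $q$ lying over some $p\in\Sigma$, choose a component $E_q$ of $E_p$ over $q$.
Let $\AAA'$ be the vector bundle that coincides with $\AAA$ outside $\Sigma$, and whose stalk at $q$ is the module $A_{E_q}$ from Section~\ref{section:DVR}.
The above computation shows that $\EEE$ is a subsheaf of $\AAA'$ of the same rank. Therefore,
$$
0\le\chi(\EEE)\le\chi(\AAA')=9-\sum_q\delta(E_q).
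$$
The number of points $q$ is a positive multiple of $3$, and $\delta(E_q)\ge 3$ by Lemma~\ref{lemma:lattice}. Hence $\Sigma$ is a single point $p$ of degree $3$,
all $\delta(E_q)$ equal $3$, and $\EEE=\AAA'$. This bundle has no cohomology, so
$$
\AAA'\cong\OOO_{\PP^1}(-1)^{\oplus 4}.
$$

Using the last part of Lemma~\ref{lemma:lattice}, we replace the three fibers of $V$ by the divisors $E_q$. This produces a normal fibration in cubic surfaces
$f'\colon V'\to\PP^1$ with $f'_*\OOO_{V'}(-K_{V'})=\AAA'$. Its relative anticanonical embedding realizes $V'$ as a hypersurface in $\PP^3\times\PP^1$,
with $-K_{V'}$ of bidegree $(1,-1)$. By adjunction, $V'$ has bidegree $(3,3)$.
Every prime divisor of $V'$ appears on $Z$, and $b_{E_q}=1$. Pushing~\eqref{eq:adjoint} forward to $V'$, we find that the proper transform $\MMM'$ of $\MMM$
has bidegree $(n,-s)$, where
$$
s=n+3n\gamma_p-l>n
$$
by~\eqref{eq:supermaximal}. The divisor $H'$ of bidegree $(1,0)$ is nef and $\MMM'$ is mobile. Thus
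$$
0\le H'\cdot M_1'\cdot M_2'=3n^2-6ns<0.
$$
This contradiction shows that~\eqref{eq:supermaximal} is impossible.
\end{proof}

\section{Birational models}
\label{section:models}

It remains to combine Propositions~\ref{proposition:centers} and~\ref{proposition:pencil} with the usual Noether--Fano argument.

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
If $\dim T>0$, let $\MMM_Y$ be the pull-back of a very ample linear system on $T$. If $T$ is a point, let $\MMM_Y=|-rK_Y|$ be very ample.
Let $\MMM\subset|mH|$ be the proper transform of $\MMM_Y$ on $X$. Choose a common resolution $Z$ of $X$ and $Y$, and denote by $M$
the pull-back to $Z$ of the class of $\MMM_Y$.

Suppose that the pair $\left(X,\frac{2}{m}\MMM\right)$ is not canonical. By Proposition~\ref{proposition:centers} there is a smooth plane cubic $C$
with $\mu=\mult_C\MMM>m/2$. We use the notation of Section~\ref{section:pencils}, and assume that $Z$ dominates $V$.
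The proper transform of $\MMM$ on $V$ has class $-nK_V+lF$, where
$$
n=m-\mu,\qquad l=2\mu-m>0.
$$
Restricting to a general fiber, we get $n\ge 0$. If $n>0$, then $K_Z+\frac{1}{n}M$ is pseudo-effective by Proposition~\ref{proposition:pencil}.

Let $\dim T>0$. Then $K_Z+cM$ is not pseudo-effective for any $c$, since its image on $Y$ is anti-ample on the fibers of $g$.
Therefore, the above pair is not canonical, and $n=0$. This means that $g\circ\varphi$ factors through the projection $X\dasharrow\PP^1$ from the plane of~$C$.
As $g$ has connected fibers, the induced map $\PP^1\to T$ is an isomorphism. The generic fibers are identified by Theorem~\ref{theorem:surface}(i).

Let $T$ be a point. Since $Y$ is terminal, we have $K_Z+\frac{1}{r}M\sim_{\QQ}D_Y$, where $D_Y$ is effective and its support is the union of all
divisors exceptional over $Y$. Suppose again that the pair is not canonical. Then $n>0$, because $\MMM$ defines a birational map.
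Pushing $K_Z+\frac{1}{n}M$ forward to $Y$, we get $1/n\ge 1/r$. The pull-back $F_Z$ of $F$ differs from the pull-back of an ample divisor on $Y$
by divisors exceptional over $Y$. Hence $K_Z+\frac{1}{n}M+\varepsilon F_Z$ is big for small $\varepsilon>0$.
This is absurd, since its image on $V$ is a multiple of $F$.

So the pair is canonical, that is, $K_Z+\frac{2}{m}M\sim_{\QQ}D_X$ for an effective divisor $D_X$ exceptional over $X$.
Pushing $D_X$ forward to $Y$ and $D_Y$ forward to $X$, we obtain $2/m=1/r$. An effective exceptional divisor is the only effective divisor in its
$\QQ$-linear equivalence class, so $D_X=D_Y$. Thus every divisor exceptional over $Y$ is exceptional over $X$. Over $\KK$, there are
$\rkPic(Z)-1$ prime divisors of either kind. Hence $\varphi$ is an isomorphism in codimension $1$. It identifies the anticanonical rings
of the Fano varieties $X$ and $Y$, and so it is an isomorphism.
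\end{proof}

\section{Automorphism groups}
\label{section:Aut}

In this section we assume only that $X$ satisfies~(A). Let $\Phi$ be its equation.
The group $G=\Aut(X)$ is a finite subgroup of $\PGL_5(\KK)$, see~\cite{MM}.

\begin{lemma}\label{lemma:3-group}
The group $G$ is a $3$-group.
\end{lemma}

\begin{proof}
Suppose that $G$ has an element of prime order $p\neq 3$, and lift it to $\sigma\in\GL_5(\KK)$.
Then $\Phi\circ\sigma=\lambda\Phi$ and $\sigma^p=\rho$ for some scalars with $\lambda^p=\rho^3$.
Hence $\lambda=\kappa^3$ and $\rho=\kappa^p$ for some $\kappa\in\KK^*$, and after rescaling we may assume that $\lambda=\rho=1$.

Let $\zeta\neq 1$ be an eigenvalue of $\sigma$, with an eigenvector $v$ over $\KK(\zeta)$. Since $\zeta^3\neq 1$, we have $\Phi(v)=0$.
So the degree of $\KK(\zeta)/\KK$ is divisible by $3$; in particular, $p\neq 2$. As $\sigma$ has only five eigenvalues, the non-trivial ones
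are exactly the numbers $\zeta^s$, where $s$ runs through the subgroup of order $3$ in $(\ZZ/p\ZZ)^*$.
The differential $d\Phi_v$ is non-zero, and $d\Phi_v\circ\sigma=\zeta^{-2}d\Phi_v$. Thus $\zeta^{-2}$ is an eigenvalue too, and
$(-2)^3\equiv 1\pmod p$. This gives $p=3$, a contradiction.
\end{proof}

\begin{lemma}\label{lemma:abelian}
The group $G$ is abelian, and $|G|\le 81$.
\end{lemma}

\begin{proof}
The obstruction to lifting $G$ to $\GL_5(\KK)$ lies in $H^2(G,\KK^*)$, and is killed both by $5$ and by $|G|$. So we may assume that $G\subset\GL_5(\KK)$.

Suppose that $G$ is not abelian. Then $\KK^5=U_3\oplus U_2$, where $U_3$ is an absolutely irreducible three-dimensional representation,
and $G$ acts on $U_2$ through an abelian quotient. Choose a central element $z$ of order $3$ in the commutator subgroup of $G$.
It preserves $\Phi$, acts trivially on $U_2$, and acts on $U_3$ by a primitive cubic root of unity. Hence $\Phi=\Phi_3+\Phi_2$, where $\Phi_i$ is a non-singular cubic form on $U_i$.
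Over an extension of degree at most $2$, there is a $G$-invariant one-dimensional subspace $U_1\subset U_2$, and $\Phi_2$ does not vanish on it by~(A).
Therefore, $X\cap\PP(U_3\oplus U_1)$ is a smooth $G$-invariant cubic surface without points. The element $z$ acts on it non-trivially,
which contradicts Theorem~\ref{theorem:surface}(ii).

Now diagonalize $G$ over $\bar{\KK}$. Since $X$ is smooth, for every $i$ the form $\Phi$ contains a monomial $x_i^2x_{j(i)}$.
The matrix of exponents of these five monomials is $2I+J$, where each row of $J$ has a single non-zero entry, equal to $1$.
The eigenvalues of $J$ have absolute value at most $1$, so $0<|\det(2I+J)|\le 3^5$. The diagonal matrices preserving the five monomials form a group of order $|\det(2I+J)|$.
It contains three scalar matrices, and its image in $\PGL_5(\bar{\KK})$ contains $G$. Thus $|G|\le 3^4$.
\end{proof}

\section{Examples}
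\label{section:examples}

Let $\Bbbk$ be an algebraically closed field of characteristic zero.
Note that if (A) and (B) both hold over some extension of $\KK$, then they hold over~$\KK$.

\begin{example}\label{example:diagonal}
Let $\KK=\Bbbk(t_1,\ldots,t_4)$, and let $X$ be given by the equation
$$
x_0^3+t_1x_1^3+t_2x_2^3+t_3x_3^3+t_4x_4^3=0.
$$
We check (A) and (B) over the field $\Bbbk((t_1))\ldots((t_4))$. If $\LL$ is an extension of degree $e$ of this field, then
its value group $\Delta$ contains $\ZZ^4$ with index $e$. If $e$ is coprime to $3$, then the values of the five coefficients are distinct in $\Delta/3\Delta$,
so $X(\LL)=\varnothing$. Let $e=3$. The ten differences of these values are pairwise non-proportional in $(\ZZ/3\ZZ)^4$, so at most one pair of values coincides in
$\Delta/3\Delta$. Hence some coordinate hyperplane contains no $\LL$-points of $X$, and there are no lines over $\LL$.
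\end{example}

\begin{example}\label{example:Q}
Let $\theta^3+\theta+1=0$, and write $x=x_0+x_1\theta+x_2\theta^2$. Using the norm and the trace of $\QQ(\theta)/\QQ$, define the integral cubic forms
$$
\Psi=\operatorname{N}(x)+8\operatorname{Tr}(x^3),\qquad \Phi=\Psi(x_0,x_1,x_2)+2u^3+4w^3.
$$
Over the ring of integers of the unramified cubic extension $\QQ_2(\theta)$ of $\QQ_2$, an invertible change of variables gives
$\Psi=z_1z_2z_3+8(z_1^3+z_2^3+z_3^3)$. So $\Phi$ defines a smooth cubic threefold $X$. We check (A) and (B) over $\QQ_2$.

Over an extension of degree coprime to $3$, the reduction of $\Psi$ has no non-trivial zeros. So the valuations of the non-zero values of $\Psi$, $2u^3$, and $4w^3$ lie in three
different classes modulo $3$. It follows that on primitive integral vectors $\Phi$ has valuation at most that of~$4$. This gives (A) for $\Phi$, and for every form congruent to it modulo~$8$.

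Suppose that $X$ contains a line over $\QQ_2(\theta)$. The values of $2u^3+4w^3$ at non-zero pairs $(u,w)$ are non-zero and have valuation coprime to $3$.
Hence the line projects isomorphically to a line in the plane with coordinates $z_i$, and on the latter line $\Psi$ takes no non-zero values of valuation divisible by $3$.
By symmetry, its equation is $z_1=\alpha z_2+\beta z_3$ with integral $\alpha$ and $\beta$. If $\alpha$ is not a unit, then $\Psi(\alpha,1,0)$ has valuation $3$, and
similarly for $\beta$. If both are units, we can make all $z_i$ units, since the residue field has $8$ elements; then $\Psi$ is a unit. Each case gives a contradiction.

The only other cubic extension is $\QQ_2(\varpi)$ with $\varpi^3=2$. In the coordinates $U=\varpi u$ and $W=\varpi^2w$, a line over this field reduces to a line over $\mathbf{F}_2$
on the cubic $\operatorname{N}(x)+U^3+W^3=0$. On the corresponding two-dimensional vector space over $\mathbf{F}_2$, the indicator function of the condition $x\neq 0$ equals the linear function $U+W$.
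Thus $x$ is a constant non-zero vector multiplied by $U+W$, and the equation becomes $UW(U+W)=0$. So all five coordinates are proportional on the line, which is absurd. This proves~(B).
\end{example}

The next example shows that (B) cannot be omitted in Theorem~\ref{theorem:main}.

\begin{example}\label{example:three-lines}
Let $\KK=\Bbbk((s))((t))$ and $\LL=\KK(\sqrt[3]{s})$. The cubic $X$ given by
$$
x_0^3+sx_1^3+t(x_2^3+sx_3^3)+t^2x_4^3=0
$$
satisfies (A) by the argument of Example~\ref{example:diagonal}, and contains a line over $\LL$. The surface of lines on $X$ is smooth and geometrically irreducible~\cite{CG}.
Since $\KK$ is complete, the $\KK$-points are Zariski dense in the Weil restriction of this surface from $\LL$ to $\KK$.
So $X$ contains three conjugate skew lines $L_1,L_2,L_3$ spanning $\PP^4$. The quadrics through them cut out these lines and their unique common transversal. The latter is defined over $\KK$,
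and so is not contained in $X$. Hence on the blow up $\tilde{X}$ of the three lines, with exceptional divisor $E$, the divisor $-K_{\tilde{X}}\sim 2H-E$ is nef. One computes
$$
(-K_{\tilde{X}})^3=6,\qquad K_{\tilde{X}}^2\cdot H=9,\qquad K_{\tilde{X}}^2\cdot E=12.
$$

A divisor $D$ irreducible over $\KK$ and contracted by the anticanonical morphism would thus be a positive multiple of $4H-3E$.
The hyperplane section through $L_i$ and $L_j$ is swept out by the quartic curves residual to $L_i\cup L_j$ in its quadric sections.
By Lemma~\ref{lemma:residual}(i) they meet $L_i\cup L_j$ in length $6$, so they intersect $D$ negatively. Then $D$ is the sum of these three surfaces,
whose class is $3H-2E$, a contradiction.

Thus the anticanonical morphism contracts no divisors, and the two-ray game on $\tilde{X}$ gives a Sarkisov link. It ends either with a Fano threefold, and then is not an isomorphism,
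or with a fibration defined by a linear system vanishing on the three lines. Neither outcome is allowed by Theorem~\ref{theorem:main}.
\end{example}

\begin{proof}[Proof of Theorem~\ref{theorem:groups}]
Lemmas~\ref{lemma:3-group} and~\ref{lemma:abelian} prove~(i), and Theorem~\ref{theorem:main} with $Y=X$ proves~(ii).
The cubic of Example~\ref{example:diagonal} carries a faithful diagonal action of $\mumu_3^4$, so (iii) follows from (i) and~(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:trivial}]
The cubic forms that are singular, or define a threefold with a non-trivial geometric automorphism, lie in a proper Zariski closed subset~\cite{MM}.
For a cubic outside this subset, (A) and (B) imply that $\Bir(X)$ is trivial by Theorem~\ref{theorem:groups}(ii).

The generic cubic specializes to the cubic of Example~\ref{example:diagonal} along a sequence of discrete valuations. Effective zero-cycles on the threefold and on its
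surface of lines specialize to effective zero-cycles of the same degree. So the generic cubic satisfies (A) and~(B).

Finally, consider the form $\Phi$ of Example~\ref{example:Q}. Up to isomorphism, $\QQ_2$ has two cubic extensions, and the lines in $\PP^4$ over each of them form a compact set.
Hence there is an integer $N\ge 3$ such that (A) and (B) hold for all integral forms congruent to $\Phi$ modulo $2^N$.
These forms have positive density, whereas a proper Zariski closed subset has density zero.
\end{proof}

\end{document}
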